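\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\h}{\mathbb{H}}
\newcommand{\RS}{\hat{\mathbb{C}}}
\newcommand{\PSL}{{\rm PSL}(2,\mathbb{C})}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\Hol}{{\rm Hol}}
\newcommand{\td}{\tilde}
\newcommand{\mc}{\mathcal}
\newcommand{\ep}{\epsilon}
\newcommand{\kp}{\kappa}

\title[Ungrafting Projective Structures]{An Ungrafting Theorem for Complex Projective Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $S$ be a closed oriented surface of genus $g\ge 2$. We prove that every complex projective structure on $S$, whatever its holonomy, is obtained by one $2\pi$-grafting along a multiloop from a structure whose Schwarzian, measured at the scale of the injectivity radius, is bounded by a polynomial in $g$. Hence grafting, change of marking and pinching account for all the non-compactness of the space of projective structures. We use the construction to study divergent paths with convergent holonomy, and to extend Goldman's classification from quasifuchsian groups to all Kleinian surface groups without parabolics, including the doubly degenerate ones.
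\end{abstract}

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\ge 2$, with universal cover $\td S$. A {\it (complex) projective structure} $C$ on $S$ is specified by an orientation-preserving immersion $f\colon\td S\to\RS$, its {\it developing map}, equivariant under a homomorphism $\rho\colon\pi_1(S)\to\PSL$, its {\it holonomy}. Two such pairs are identified when they differ by an isotopy and a M\"obius transformation. Let $\mc P$ be the space of projective structures on $S$, and let $\mc P_\rho$ be the fiber over $\rho$ of the holonomy map $\Hol$. Gallo, Kapovich and Marden \cite{GKM} showed that $\mc P_\rho$ is non-empty exactly when $\rho$ is non-elementary and lifts to ${\rm SL}(2,\C)$. The problem of describing $\mc P_\rho$ goes back to Hejhal \cite{He} and Hubbard \cite{Hu}. The basic tool is the following surgery, which does not change the holonomy.

\begin{definition}
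An essential simple loop $\mu$ on $C$ is {\bf admissible} if $\rho(\mu)$ is loxodromic and $f$ is injective on a lift of $\mu$. Then $\mu$ also embeds in the torus $(\RS\setminus{\rm Fix}\,\rho(\mu))/\langle\rho(\mu)\rangle$, and cutting this torus along $\mu$ gives a {\bf Hopf cylinder}. If $M$ is a multiloop made of admissible loops, the {\bf grafting} $\Gr_M(C)$ is obtained by cutting $C$ along $M$ and inserting these cylinders.
\end{definition}

Goldman \cite{Go} proved that every structure with quasifuchsian holonomy is $\Gr_M(C_0)$, where $C_0$ is a component of the conformal boundary. Baba \cite{B2} proved the analogue for Schottky holonomy. In both cases the developing map of $C_0$ is injective, so its Schwarzian obeys Nehari's bound. For a general $\rho$ no developing map is injective. We show that a bound of Nehari's type survives nevertheless.

Let $X$ be the Riemann surface underlying $C$, and let $q_C$ be the Schwarzian derivative of $f$ with respect to the Fuchsian uniformization of $X$. For $x\in X$, let $\|q_C\|(x)$ be its pointwise norm in the Poincar\'e metric, and let $r(x)$ be the minimum of $1$ and the injectivity radius of that metric at $x$.\\

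\noindent{\bf Theorem \ref{main}} {\it There is an absolute constant $A$ with the following property. For every projective structure $C$ on $S$, there are a projective structure $C_0$ and an admissible multiloop $M$ on $C_0$ such that $C=\Gr_M(C_0)$ and}
$$\|q_{C_0}\|(x)\le \frac{A\,g^5}{r(x)^2}\qquad\text{\it for all } x.$$

\noindent\emph{A remark on Theorem \ref{main}:} The factor $r(x)^{-2}$ cannot be removed (\S\ref{Size}). We have not tried to optimize the power of $g$.\\

Theorem \ref{main} has two immediate consequences.\\

\noindent{\bf Corollary \ref{GKMbound}} {\it Every non-elementary representation that lifts to ${\rm SL}(2,\C)$ is the holonomy of a projective structure satisfying the bound above.}\\

\noindent{\bf Corollary \ref{compact}} {\it Every sequence in $\mc P$ has a subsequence of the form $\Gr_{M_n}(C_n')$, where the unmarked structures $C_n'$ converge to a projective structure on a stable curve with at worst regular singular points at the nodes.}\\

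The closest earlier work is due to Baba. In \cite{B1} he decomposed an arbitrary $C$ into Schottky pieces and Hopf cylinders. Those cylinders come from closed leaves of the bending lamination, so a typical $C$ has none, however large its Schwarzian. In \cite{B3} he compared two given structures with the same holonomy and nearby bending laminations, using train tracks whose branches develop into round annuli. We borrow this idea. What we add is a way to produce the smaller structure from $C$ alone, with estimates that are uniform over all of $\mc P$, thin parts included.

The map $\Hol$ is a local homeomorphism, but paths do not always lift \cite{He}. Kapovich asked how a path in $\mc P$ can diverge while its holonomy converges (\cite[\S 7]{Ka}, \cite[\S 12]{GKM}). Baba \cite{B5} analyzed the case where the conformal structure is pinched along one loop. The next theorem makes no assumption on the conformal structures. We write $C\cong(\tau,L)$ in Thurston's coordinates (\S\ref{Th}), and $\tau_*$ is a fixed hyperbolic structure.\\

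\noindent{\bf Theorem \ref{paths}} {\it Let $C_t\cong(\tau_t,L_t)$, $t\ge0$, be a path in $\mc P$ that does not converge, and whose holonomy representations converge to $\rho$. Then $\tau_t$ leaves every compact subset of Teichm\"uller space. Moreover, if $t_n\to\infty$ and $\gamma_n$ are loops with $\ell_{\tau_{t_n}}(\gamma_n)/\ell_{\tau_*}(\gamma_n)\to0$, then no Hausdorff accumulation point of $(\gamma_n)$ is realized by $\rho$.}\\

Finally, we determine $\mc P_\rho$ completely for a class of representations to which Goldman's argument does not apply, since their limit sets may fill the sphere.\\

\noindent{\bf Theorem \ref{kleinian}} {\it Let $\rho$ be discrete and faithful, without parabolics. Then Goldman's multiloop extends to an injection from $\mc P_\rho$ to the set of isotopy classes of multiloops. Its image contains every non-empty multiloop. It contains the empty one exactly when some structure in $\mc P_\rho$ has an injective developing map.}\\

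For example, the projective structures whose holonomy is the fiber group of a closed hyperbolic mapping torus correspond bijectively to the non-empty multiloops. Graftings with singly degenerate holonomy were constructed by Bromberg \cite{Bm} and Ito \cite{It}. We know of no earlier classification in the doubly degenerate case.

The structure $C_0$ in Theorem \ref{main} is not canonical. We do not settle the question of \cite[\S12]{GKM} whether any two points of $\mc P_\rho$ are related by graftings and their inverses; see \cite{B4} for generic $\rho$.\\

\noindent{\bf An outline of the proofs:}
We cover the bending lamination of $C$ by $O(g)$ thin rectangles whose ends develop into round circles (\S\ref{Rect}). Each end winds around its circle some number of times, and these numbers satisfy the switch conditions up to a bounded error. Rounding them down to an exact solution tells us how many strips of width $2\pi$ to draw in each rectangle. The strips close up into Hopf cylinders, and $C_0$ is what remains when they are removed (\S\ref{Remove}). Every rectangle of $C_0$ has bounded width. Therefore every point of $C_0$ lies on a short essential curve, and this bounds the Schwarzian (\S\ref{Size}).

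The multiloop $M$ stays admissible under a perturbation of $C_0$ whose size does not depend on $M$. This gives Theorem \ref{paths} (\S\ref{Paths}). For Theorem \ref{kleinian}, we graft a sequence of quasifuchsian structures and use Cannon--Thurston maps to show that a grafting loop keeps bounded length, which rules out divergence (\S\ref{Deg}).

\section{Notation}

\noindent {\it loop}: an essential simple closed curve.\\
{\it multiloop}: a finite disjoint union of loops, possibly empty, possibly with parallel components.\\
$\ell_\tau(\gamma)$: the geodesic length of $\gamma$ in a hyperbolic structure $\tau$.\\
$\ell_\rho(\gamma)$: the translation length of $\rho(\gamma)$ in $\h^3$.\\
$i(\gamma,\gamma')$: the geometric intersection number.\\
$|L|$: the support of a measured lamination $L$.

\section{Preliminaries}

\subsection{Thurston's Coordinates}\label{Th}
(See \cite{KT}, \cite{KP}, \cite[\S4]{Du}, \cite[\S3]{B1}.)
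A {\it round disk} in the universal cover $\td C$ is an open set that $f$ maps homeomorphically onto a round disk of $\RS$. The {\it Thurston metric} is the pointwise infimum of the Poincar\'e metrics of the round disks.

A structure $C$ corresponds to a hyperbolic structure $\tau$ and a measured geodesic lamination $L$ on it, and we write $C\cong(\tau,L)$. There are a lamination $L'$ on $C$, a collapsing map $\kp\colon C\to\tau$ and a $\rho$-equivariant bending map $\beta\colon\h^2\to\h^3$. We use the same letters for lifts, and we put $\Psi=\beta\circ\kp$. A {\it plaque} is the closure of a complementary region of the lifted lamination. We need the following properties, in which $C$ carries its Thurston metric.
\begin{itemize}
\item[(T1)] The map $\kp$ is $1$-Lipschitz. It is a local isometry off $|L'|$, and it maps each leaf of $L'$ isometrically onto a leaf of $L$. It is injective except over closed leaves, whose preimages are flat cylinders foliated by leaves of $L'$.
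\item[(T2)] The map $\beta$ is $1$-Lipschitz, and it maps leaves and plaques isometrically into geodesics and planes.
\item[(T3)] For $z\in\td C$, the ray from $\Psi(z)$ to $f(z)$ is orthogonal to a plane $H_z$ that contains the $\Psi$-image of the leaf or plaque through $z$. The Thurston metric at $z$ is the pullback by $f$ of the visual metric from $\Psi(z)$.
\item[(T4)] The map $f$ is injective on plaques and takes leaves to circular arcs.
\end{itemize}
In particular $\ell_\rho(\gamma)\le\ell_\tau(\gamma)$, and $\ell_\tau(\gamma)$ is at most the Thurston length of any curve homotopic to $\gamma$.

\subsection{The Thurston Metric and the Schwarzian}
The inverse of $f$ is univalent on the image of every round disk. By the Schwarz lemma, the Poincar\'e metric of $X$ is at most the Thurston metric. By the Kraus--Nehari inequality, $|q_C|$ is at most $3/2$ times the area density of the Thurston metric.

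\begin{lemma}\label{bloch}
Suppose that every point of $C$ lies on a homotopically non-trivial closed curve of Thurston length at most $B$. Then $\|q_C\|(x)\le A_0B^2/r(x)^2$ for all $x$, where $A_0$ is absolute.
\end{lemma}

\begin{proof}
Identify the Poincar\'e disk of radius $r=r(x)$ about $x$ conformally with the unit disk, so that $x=0$, and write $q_C=\phi(\zeta)d\zeta^2$. Then $\|q_C\|(x)=|\phi(0)|/(4\tanh^2(r/2))$. We may assume that $\phi(0)\neq0$. Let $\zeta_0$ maximize $(1-|\zeta|)^2|\phi(\zeta)|$, and put $d=1-|\zeta_0|$. Then $|\phi|\le4|\phi(\zeta_0)|$ on $|\zeta-\zeta_0|\le d/2$. By the Schwarz lemma, $|\phi|\ge|\phi(\zeta_0)|/2$ on $|\zeta-\zeta_0|\le d/20$. A non-trivial curve through $\zeta_0$ must leave this disk, so
$$\sqrt{3/2}\;B\ \ge\ \frac{d}{20}\sqrt{|\phi(\zeta_0)|/2}\ \ge\ \frac1{30}\sqrt{|\phi(0)|}.\qedhere$$
\end{proof}

\subsection{Aligned Points}
Let $l$ be an oriented geodesic in $\h^3$ with an arclength parameter. Normalize $\RS$ so that $l$ runs from $0$ to $\infty$ and the plane orthogonal to $l$ at $l(x)$ is bounded by the circle of radius $e^x$.

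\begin{definition}
A point $z\in\td C$ is {\bf $\ep$-aligned} with $l$ at height $x$ if some unit vector tangent to $H_z$ at $\Psi(z)$ is $\ep$-close to $l'(x)$. If $z$ lies on a leaf, we require the vector to be tangent to the image of that leaf.
\end{definition}

\begin{lemma}\label{aligned}
If $z$ is $\ep$-aligned with $l$ at height $x$ and $\ep$ is small, then $f(z)\ne0,\infty$. Up to errors bounded by an absolute multiple of $\ep$, we have $\log|f(z)|=x$, the Thurston norm of $d\log f$ at $z$ is $1$, and the derivative of $\log f$ along the leaf through $z$, if there is one, is $1$.
\end{lemma}

\begin{proof}
By (T3), these quantities are smooth functions of the frame formed by the given vector and the normal to $H_z$. When $\ep=0$, the plane $H_z$ bounds a half-plane with $0$ on its edge, $f(z)$ is the point of modulus $e^x$ on its central ray, and the assertions hold exactly. The stabilizer of $l$ acts transitively on such frames, so the errors are uniform.
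\end{proof}

\subsection{A Criterion for Admissibility}

\begin{lemma}\label{criterion}
Suppose that a lift of a simple closed curve $\mu$ is divided periodically into arcs $\mu_j$, and that $(c_j)$ is a corresponding $\rho(\mu)$-periodic sequence of round circles. Assume that $c_j$ and $c_{j+1}$ are disjoint, that $f$ embeds $\mu_j$ as a properly embedded arc joining them in the annulus between them, and that consecutive annuli lie on opposite sides of their common circle. Then $\mu$ is admissible.
\end{lemma}

\begin{proof}
The circles bound strictly nested disks. So $\rho(\mu)$ maps a closed disk into its interior and is loxodromic. The annuli have disjoint interiors, so $f$ is injective on the lift.
\end{proof}

\section{Rectangles Along the Bending Lamination}\label{Rect}

Let $C\cong(\tau,L)$, and fix $\ep_0\in(0,10^{-3}]$. In \S\S\ref{Rect}--\ref{Size}, {\it all constants, including those implied by $O(\cdot)$, depend only on $\ep_0$.}

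Call a closed geodesic of $\tau$ {\it short} if its length is less than $\ep_0$. Its {\it collar} is the open annulus bounded by the two equidistant curves of length $1$. Let $T$ be the complement of the collars. By the collar lemma \cite[Ch.~4]{Bu}, the collars are disjoint, and the injectivity radius on the $2$-neighborhood of $T$ is at least a constant $\delta\in(0,1)$. A leaf of $L$ that meets a collar either is its core or crosses it, meeting each equidistant curve once per crossing. In the second case it is nearly orthogonal to those curves within distance $2$ of $T$.

\begin{lemma}\label{ties}
There are constants $0<a<b<1/100$ such that, for every small $\eta>0$, there are $O(g/\eta^2)$ disjoint geodesic segments on $\tau$, called {\bf ties}, with these properties.
\begin{itemize}
\item[(i)] Each tie has length at most $6\eta$, crosses $|L|$, has its endpoints off $|L|$, and lies within distance $2b$ of $T$.
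\item[(ii)] Along any leaf, consecutive crossings with ties are at least $a$ apart.
\item[(iii)] Starting at any point of $|L|\cap T$, the leaf crosses a tie within length $3b$ in one of the two directions.
\end{itemize}
\end{lemma}

\begin{proof}
Put $b=\delta/101$. For $x\in|L|\cap T$, let $Q(x;s,t)$ be the set of points within distance $t$ of the leaf through $x$ whose projection to that leaf is within $s$ of $x$. All these sets will lie in embedded disks, and we work in a lift of such a disk. We use the fact that, if a point moves a distance $s$ along a geodesic, then the hyperbolic sine of its distance to a disjoint geodesic changes by a factor of at most $e^s$.

Choose $x_1,x_2,\ldots\in|L|\cap T$ with $x_k\notin Q(x_j;b,\eta)$ for all $j<k$, for as long as possible. These points are $\eta$-separated, so there are $O(g/\eta^2)$ of them, and the sets $Q(x_j;b,\eta)$ cover $|L|\cap T$. By the fact above, the sets $Q(x_j;b/4,\eta/8)$ are pairwise disjoint. If $x_j\in Q(x_k;4b,30\eta)$, then $Q(x_j;b/4,\eta/8)\subset Q(x_k;5b,61\eta)$. Comparing areas, for each $k$ this happens for at most $N_0$ indices $j$, where $N_0\geq 1$ is absolute. Put $a=b/(10N_0)$.

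Now choose points $y_k$ successively. Take $y_k$ on the leaf of $x_k$, within $b$ of $x_k$, and at distance at least $2a$ from every $y_j$ with $j<k$ and $x_j\in Q(x_k;4b,30\eta)$. This is possible because the forbidden intervals have total length at most $4aN_0<2b$. Let $\sigma_k$ be a segment orthogonal to the leaf at $y_k$, extending between $2\eta$ and $3\eta$ on each side, with endpoints off $|L|$.

Then (i) holds. Every leaf meeting $Q(x_k;b,\eta)$ crosses $\sigma_k$ within length $3b$, which gives (iii). Suppose that $\sigma_j$ and $\sigma_k$, with $j<k$, meet or are joined by a leaf segment shorter than $a$. Then $x_j\in Q(x_k;4b,30\eta)$ and $d(y_j,y_k)<2a$, contrary to the choice of $y_k$. Finally, a leaf cannot return to the same tie within length $a$, because $a$ is much smaller than $\delta$.
\end{proof}

The ties cut all leaves, except the short closed ones, into segments. Call two such segments {\it parallel} if they are isotopic in the surface cut along the ties, through arcs avoiding the endpoints of the ties. An Euler characteristic count shows that there are $O(g/\eta^2)$ parallel classes. Each class is open and closed, because the endpoints of the ties are off $|L|$. Its two outermost segments bound, together with two subarcs of ties, a quadrilateral $R$. (It reduces to a segment if the class has only one member.) These quadrilaterals have disjoint interiors. By convexity of the distance function, each point of $R$ is within $6\eta$ of each leaf segment of $R$.

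We now pass to $C$ and make the ties round.

\begin{proposition}\label{rect}
There are $O(g)$ disjoint arcs on $C$, called {\bf round ties}, and $O(g)$ {\bf rectangles} $\hat R$ with disjoint interiors, with the following properties.
\begin{itemize}
\item[(a)] Each rectangle has two sides on leaves of $L'$ and two ends on round ties, and $\kp(\hat R)$ agrees with a quadrilateral $R$ outside the $a$-neighborhood of the ends of $R$. The rectangles cover all of $|L'|$ except the part over short closed leaves.
\item[(b)] The map $f$ immerses each lifted round tie into a round circle.
\item[(c)] For a lifted rectangle $\hat R$, the two circles at its ends are disjoint. Normalize them to have center $0$ and radii $1$ and $e^{X_R}$, where $X_R>0$. Then $X_R\ge a/3$, and $w=x+iy=\log f$ maps $\hat R$ homeomorphically onto a region
$$0\le x\le X_R,\qquad y_-(x)\le y\le y_+(x).$$
The functions $y_\pm$ have slope at most $1$ in absolute value and oscillation at most $\pi$.
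\item[(d)] On $\hat R$, the leaves have slope at most $1/100$ in absolute value, $|dw|$ is within a factor $2$ of the Thurston metric, and $\Psi(z)$ is within $1/100$ of $l_R(x)$, where $l_R$ is the geodesic from $0$ to $\infty$.
\end{itemize}
\end{proposition}

\begin{proof}
We work in the universal cover and make one choice in each orbit. Let $\sigma$ be a tie. Cut the two outermost leaves through $\sigma$ at distance $a/4$ on either side of it, and let $B$ be the quadrilateral that they span. By Lemma \ref{ties}(ii), distinct quadrilaterals $B$ are disjoint when $\eta$ is small, since otherwise one leaf would cross both ties within length $a$.

The leaves through $\sigma$ stay $O(\eta)$-close to each other for unit time. By (T2), their images are geodesics that are $O(\eta)$-close in the unit tangent bundle. A point of $B$ off the lamination is $O(\eta)$-close to a boundary leaf of its plaque. Hence every point of $\kp^{-1}(B)$ is $O(\eta)$-aligned with the image of one fixed leaf. Put height $0$ at $\sigma$. By Lemma \ref{aligned}, the harmonic function $\log|f|$ on $\kp^{-1}(B)$ has no critical points, increases along the leaves, and has opposite signs at the two ends. So its zero set is a single arc $\hat\sigma$, which crosses each leaf once. This is the round tie. Its image $\kp(\hat\sigma)$ is $O(\eta)$-close to $\sigma$.

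Define $\hat R$ by moving the ends of $\kp^{-1}(R)$ along the leaves to the round ties. Then (a) and (b) hold. The leaf segments of $\hat R$ have length at least $a/2$. At their endpoints, their $\Psi$-images are $O(\eta)$-close to being normal to the planes spanned by the two circles. So, when $\eta$ is small compared with $a$, these planes are disjoint, and the segments are $O(\eta/a)$-close to their common perpendicular $l_R$. By convexity, this estimate does not depend on the length of the segments. As before, it follows that all of $\hat R$ is $O(\eta/a)$-aligned with $l_R$. We now fix $\eta$, depending only on $\ep_0$, so small that Lemma \ref{aligned} gives (d) and $X_R\ge a/3$.

The function $x$ on $\hat R$ is harmonic without critical points, constant on the ends, and strictly monotone on the sides. So each of its level sets is one arc joining the two sides, and $y$ is strictly monotone along that arc. Therefore $w$ is a homeomorphism onto a region between two graphs. By (T4), each side develops onto a circular arc along which the distance to $0$ is strictly monotone. Such an arc lies in a closed half-plane bounded by a line through $0$. This bounds the oscillation.
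\end{proof}

\section{Removing Hopf Cylinders}\label{Remove}

On each side of a round tie, the ends of rectangles form a family of disjoint arcs. A {\it passage} is a non-empty intersection of an end on one side with an end on the other side. There are $O(g)$ passages. For a passage $e$, let $t(e)$ be the number of complete turns that $f$ makes around the circle along $e$.

An end of a rectangle consists of passages and of the gaps between them. Each gap lies in a plaque, so it makes less than one turn, by (T4). Hence an end containing $k$ passages makes $\sum t(e)+O(k)$ turns. By Proposition \ref{rect}(c), the numbers of turns made by the two ends of a rectangle differ by at most $1$.

\begin{lemma}\label{round}
There are integers $n(e)\ge0$ such that
\begin{itemize}
\item[(i)] for each rectangle $\hat R$, the sums of $n(e)$ over its two ends have a common value $n_R$;
\item[(ii)] either $n(e)=0$ or $n(e)\le t(e)-7$;
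\item[(iii)] each end of $\hat R$ makes at most $n_R+O(g)$ turns.
\end{itemize}
\end{lemma}

\begin{proof}
Form a directed graph with two vertices for each rectangle, one for each direction of travel, and two edges for each passage, one for each direction of crossing. Give both edges of $e$ the weight $\max\{0,\lfloor (t(e)-7)/2\rfloor\}$. At a vertex, the incoming and outgoing weights differ by at most a constant times the number of edges there. So the sum of the absolute values of these differences is $O(g)$.

If some vertex has excess outgoing weight, then a simple directed path of edges of positive weight leads from it to a vertex with excess incoming weight. Subtract $1$ along this path. After $O(g)$ such steps, every vertex is balanced. Let $n(e)$ be the sum of the remaining weights on the two edges of $e$. Adding the balance equations at the two vertices of $\hat R$ gives (i), and (ii) is clear. Each step lowers the sum over an end by at most $2$, which gives (iii).
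\end{proof}

In each passage $e$ with $n(e)>0$, choose $n(e)$ disjoint closed arcs, each making exactly one turn, and leave at least three complete turns unused at both extremities of $e$. In the coordinate $w$ of a rectangle, the chosen arcs are vertical segments of length $2\pi$, and there are $n_R$ of them on each end. Let $y_k$ and $y_k'$ be the lower endpoints of the $k$-th lowest arcs on the two ends. Let $h_k\colon[0,X_R]\to\mathbb R$ equal $y_k$ on the first third of the interval and $y_k'$ on the last third, and be affine in between. The $k$-th {\it strip} is
$$h_k(x)\le y\le h_k(x)+2\pi.$$
The strips are disjoint. By Proposition \ref{rect}(c), they stay at vertical distance at least $4\pi$ from the sides of $\hat R$. By Lemma \ref{round}(iii), we have $|y_k-y_k'|=O(g)$, so the slopes of the $h_k$ are $O(g)$.

The strips fit together across the passages, and they form finitely many disjoint annuli in $C$. The two boundary curves of each annulus are matched by $w\mapsto w+2\pi i$. This matching is consistent at the round ties, and it preserves $f$. Remove the interiors of the annuli and glue their boundaries accordingly. We obtain a projective surface $C_0$, on which the glued curves form a union $M$ of disjoint simple closed curves. Collapsing the vertical segments of the strips gives a map $\pi\colon C\to C_0$, which we use to mark $C_0$.

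\begin{proposition}\label{surgery}
The multiloop $M$ is admissible on $C_0$, and $C=\Gr_M(C_0)$.
\end{proposition}

\begin{proof}
The map $f$ descends to a developing map of $C_0$ with the same holonomy. A lifted component $\mu$ of $M$ crosses each rectangle as a graph over $x$. Leaves cross the round ties transversally, so the round annuli of two consecutive rectangles lie on opposite sides of their common circle. Thus $\mu$ is admissible, by Lemma \ref{criterion}. These round annuli fill the complement of the fixed points of $\rho(\mu)$. Each removed strip covers its round annulus exactly once, apart from the identification of its two edges. So the annulus removed along $\mu$ is the Hopf cylinder of $\mu$.
\end{proof}

\section{The Size of the Ungrafted Structure}\label{Size}

Put $\hat R_0=\pi(\hat R)$. The coordinate $w$ descends to a homeomorphism from $\hat R_0$ onto the region
$$0\le x\le X_R,\qquad y_-(x)\le y\le y_+(x)-2\pi n_R,$$
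which has vertical width $O(g)$. The complement of $M$ in $C_0$ is a subset of $C$. It therefore inherits the Thurston metric of $C$, which we call $m$, and the map $\Psi$. We regard $m$ as a conformal metric on $C_0$, discontinuous along $M$. The estimates for $|dw|$ and $\Psi$ in Proposition \ref{rect}(d) hold on $\hat R_0$, with $m$ as the metric.

\begin{lemma}\label{compare}
The Thurston metric of $C_0$ is at most $O(1)\,m$.
\end{lemma}

\begin{proof}
Put $s=a/50$. We claim that $\Psi$ moves by at most $1$ along any path in $\td C_0$ of $m$-length at most $s$. If the path avoids the lifts of $M$, this holds because $\Psi$ is $1$-Lipschitz. Otherwise, consider a point where it meets a lift of $M$, in a rectangle $\hat R_0$. The path is too short to reach a side of $\hat R_0$. It can reach an end only if that point lies in the adjacent third of $\hat R_0$, where $M$ is horizontal. In that case it meets the end close to $M$, hence well inside one passage, and it is again too short to reach a side or the far end of the next rectangle. So the path stays in at most two adjacent rectangles. The claim now follows from Proposition \ref{rect}(d).

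Let $z\in\td C_0$ be a point off the lifts of $M$, and give $\RS$ the visual metric from $\Psi(z)$. Visual metrics from points at distance at most $1$ differ by a factor of at most $e$. By (T3) and the claim, the developing map of $C_0$ distorts lengths by a factor of at most $e$ on the $m$-ball of radius $s$ about $z$. Hence every radius of the spherical disk of radius $s/3$ about the image of $z$ lifts, and this disk lifts to a round disk about $z$. Its Poincar\'e metric at $z$ is $O(1/s)\,m$. By continuity of the Thurston metric, the bound also holds along $M$.
\end{proof}

\begin{lemma}\label{path}
Let $c$ be a path of length $\ell$ in $\h^2$, made of finitely many geodesic or equidistant arcs. Suppose that it avoids the lifts of short closed leaves and meets the $\kp$-images of at most $N$ lifted rectangles. If $z,z'\in\td C$ lie over its endpoints, then the $m$-distance between $\pi(z)$ and $\pi(z')$ is $O(\ell+Ng)$.
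\end{lemma}

\begin{proof}
If $z_1$ and $z_2$ lie in one lifted rectangle $\hat R$, then their $x$-coordinates differ by at most $d(\kp(z_1),\kp(z_2))+1$, by Proposition \ref{rect}(d). So $\pi(z_1)$ and $\pi(z_2)$ are joined in $\hat R_0$ by a path of $m$-length $O(d(\kp(z_1),\kp(z_2))+g)$.

Take a path from $z$ to $z'$ that $\kp$ maps monotonically onto $c$, and follow its image under $\pi$. Whenever the path meets a rectangle, go directly to its last point in that rectangle, as above. This happens at most $N$ times. Outside the rectangles the path avoids $L'$, and there $\kp$ is a local isometry.
\end{proof}

\begin{theorem}[Ungrafting]\label{main}
There is an absolute constant $A$ with the following property. For every projective structure $C$ on $S$, there are a projective structure $C_0$ and an admissible multiloop $M$ on $C_0$ such that $C=\Gr_M(C_0)$ and $\|q_{C_0}\|(x)\le Ag^5/r(x)^2$ for all $x$.
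\end{theorem}

\begin{proof}
Take $\ep_0=10^{-3}$, and let $C_0$ and $M$ be as in Proposition \ref{surgery}. By Lemmas \ref{bloch} and \ref{compare}, it suffices to find, for each $z\in C$, a non-trivial closed curve through $\pi(z)$ of $m$-length $O(g^2\log g)$.

{\it Case 1.} Suppose that $\kp(z)$ is within distance $1$ of $T$. By comparing areas, $\kp(z)$ lies on a non-trivial closed curve of length at most $2\log(4g)$. If this curve leaves the $1$-neighborhood of $T$, follow it only until that moment, go once around the collar, and return. We obtain a non-trivial closed curve $c$ through $\kp(z)$, of length $O(\log g)$, in the $1$-neighborhood of $T$.

By Lemma \ref{ties}(iii) and the description of leaves in collars, the part of $\kp(\hat R)$ within distance $2$ of $T$ is at bounded distance from the ends of $R$. The injectivity radius there is at least $\delta$. So a unit ball centered on a lift of $c$ meets the images of $O(1)$ lifts of each rectangle. Hence one period of that lift meets the images of $O(g\log g)$ lifted rectangles, and Lemma \ref{path} applies.

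{\it Case 2.} Suppose that $\kp(z)$ lies deeper in a collar, but not on a short closed leaf. Let $c$ be the curve through $\kp(z)$ equidistant from the core. Its length is less than $1$. It meets only rectangles that cross the collar. Each of them crosses the collar once and meets $c$ in a single arc. So Lemma \ref{path} applies with $N=O(g)$.

{\it Case 3.} Suppose that $\kp(z)$ lies on a short closed leaf. Then the leaf of $L'$ through $z$ is closed, is shorter than $\ep_0$, and misses all rectangles.
\end{proof}

Together with the existence theorem of \cite{GKM}, this gives:

\begin{corollary}\label{GKMbound}
Every non-elementary representation $\pi_1(S)\to\PSL$ that lifts to ${\rm SL}(2,\C)$ is the holonomy of a projective structure $C_0$ with $\|q_{C_0}\|(x)\le Ag^5/r(x)^2$ for all $x$.
\end{corollary}

\begin{corollary}\label{compact}
Every sequence in $\mc P$ has a subsequence of the form $\Gr_{M_n}(C_n')$, where the Riemann surfaces underlying $C_n'$ converge in the Deligne--Mumford compactification, and the unmarked structures $C_n'$ converge away from the nodes to a projective structure with at worst regular singular points at the nodes.
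\end{corollary}

\begin{proof}
Apply Theorem \ref{main}, and pass to a subsequence along which the Poincar\'e metrics of the $C_n'$ converge geometrically. The Schwarzians are uniformly bounded on compact sets away from the nodes, so a further subsequence converges. In a cusp coordinate $\zeta$, the area density of the Poincar\'e metric divided by $r^2$ is comparable to $|\zeta|^{-2}$. So the limit differential has poles of order at most two. The same is true of the Schwarzian of the Fuchsian structure in that coordinate.
\end{proof}

\noindent{\it Remark:} The factor $r(x)^{-2}$ is needed even in Corollary \ref{GKMbound}. Suppose that $\|q_C\|\le K$ everywhere. By Nehari's criterion, $f$ is injective on Poincar\'e disks of a radius depending only on $K$. So no very short loop has trivial holonomy. By Koebe's theorem, the Thurston metric is at most $K'$ times the Poincar\'e metric, where $K'$ depends only on $K$. Now let $\rho$ map onto a Schottky group whose non-trivial elements all have sufficiently large translation length. Then $\rho$ kills every curve of bounded Poincar\'e length. It follows that $X$ has no very short loops. But then $\pi_1(S)$ is generated by curves of bounded length, and $\rho$ is trivial, a contradiction.

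\section{Divergent Paths}\label{Paths}

\begin{proposition}\label{section}
Let $C_n\cong(\tau_n,L_n)$ be projective structures whose holonomies converge to $\rho$ in the character variety, and suppose that the $\tau_n$ lie in a compact subset of Teichm\"uller space. Then there is a neighborhood $U$ of $\rho$ such that, for infinitely many $n$, some continuous section $s_n\colon U\to\mc P$ of $\Hol$ passes through $C_n$.
\end{proposition}

\begin{proof}
Choose $\ep_0$ smaller than the systoles of all the $\tau_n$, so that there are no collars. Write $C_n=\Gr_{M_n}(C_n')$ by Proposition \ref{surgery}. By Lemmas \ref{compare} and \ref{path}, each fixed closed curve has bounded Thurston length on $C_n'$, hence bounded Poincar\'e length. So the underlying Riemann surfaces are bounded in Teichm\"uller space. The Schwarzians are bounded, by Lemma \ref{bloch}. Thus, along a subsequence, $C_n'$ converges to some $C'\in\mc P_\rho$. In particular $\rho$ is non-elementary. Represent the structures near $C'$ by developing maps on $\td S$ that depend continuously on the structure, in the $C^1$ topology on compact sets.

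We claim that $M_n$, regarded as a fixed subset of $S$, is admissible for every structure $C''$ in a neighborhood $V$ of $C'$ that does not depend on the large index $n$.

For each $n$ there are boundedly many rectangles, and they have bounded length. Lift each of them, together with its neighbors, to lie over a fixed bounded part of the universal cover of $\tau_n$. A fixed generating set of $\pi_1(S)$ moves the points of these lifts by a bounded amount, both in the Poincar\'e metric of $C_n'$ (Lemmas \ref{compare} and \ref{path}) and after applying $\Psi$. Since the actions on $\td S$ and $\h^3$ converge to non-elementary actions, these lifts lie in a fixed compact subset of $\td S$, and their $\Psi$-images lie in a fixed compact subset of $\h^3$. So the M\"obius transformations that normalize them in Proposition \ref{rect}(c) stay in a compact set.

In each orbit of round ties, choose one that contains an end of a chosen rectangle, and keep its circle unchanged. Define the other circles by equivariance under the holonomy of $C''$. If $C''$ is close to $C'$ and $n$ is large, then the circles of the chosen rectangles move only slightly. Using the new circles and the developing map of $C''$, define a function $x''$ near each chosen rectangle as in Proposition \ref{rect}(c). Then $x''-x$ and $|dx''-dx|/|dw|$ are uniformly small.

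Consider an arc of $M_n$ in the rectangle, prolonged by length $a/20$ beyond both ends. Its slope in the coordinate $w$ is bounded independently of $n$. Indeed, it is $O(g)$ in the middle third, and on the prolongations the arc is nearly parallel to the leaves. So $x''$ is strictly increasing along this arc, and the arc crosses each of the two new circles exactly once, close to the old round ties. Lemma \ref{criterion} now proves the claim.

The Hopf cylinders along $M_n$ vary continuously with $C''\in V$, so $\Gr_{M_n}\colon V\to\mc P$ is continuous. By Hejhal's theorem \cite{He}, we may shrink $V$ so that $\Hol$ maps it homeomorphically onto a neighborhood $U$ of $\rho$. Put $s_n=\Gr_{M_n}\circ(\Hol|_V)^{-1}$.
\end{proof}

Fix a hyperbolic structure $\tau_*$ on $S$. We say that $\rho$ {\it realizes} a geodesic lamination $\nu$ on $\tau_*$ if a $\rho$-equivariant Lipschitz map $\h^2\to\h^3$ takes the lifted leaves of $\nu$ to uniform quasigeodesics. For instance, this holds if $\nu$ is realized by a pleated surface.

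We recall that a sequence $(\tau_n)$ leaves every compact subset of Teichm\"uller space only if there are loops $\gamma_n$ with $\ell_{\tau_n}(\gamma_n)/\ell_{\tau_*}(\gamma_n)\to0$.

\begin{lemma}\label{unrealized}
Let $C_n\cong(\tau_n,L_n)$ have holonomy representations $\rho_n\to\rho$. Let $\gamma_n$ be loops with $\ell_{\tau_n}(\gamma_n)/\ell_{\tau_*}(\gamma_n)\to0$, whose $\tau_*$-geodesics converge to $\nu$ in the Hausdorff topology. Then $\rho$ does not realize $\nu$.
\end{lemma}

\begin{proof}
Suppose that it does. Choose uniformly Lipschitz $\rho_n$-equivariant maps $\h^2\to\h^3$ that converge on compact sets to a $\rho$-equivariant map. For any $D$ and all large $n$, each segment of length $D$ of $\gamma_n$ is close to a leaf of $\nu$. So its image is a quasigeodesic with constants independent of $D$. By the local-to-global principle, the images of the lifts of $\gamma_n$ are uniform quasigeodesics for large $n$. Hence $\ell_{\tau_n}(\gamma_n)\ge\ell_{\rho_n}(\gamma_n)\ge c\,\ell_{\tau_*}(\gamma_n)$ for some $c>0$, a contradiction.
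\end{proof}

\begin{theorem}\label{paths}
Let $C_t\cong(\tau_t,L_t)$, $t\ge0$, be a path in $\mc P$ that does not converge as $t\to\infty$, and whose holonomy representations converge to $\rho$. Then $\tau_t$ leaves every compact subset of Teichm\"uller space. Moreover, if $t_n\to\infty$ and $\gamma_n$ are loops with $\ell_{\tau_{t_n}}(\gamma_n)/\ell_{\tau_*}(\gamma_n)\to0$, then no Hausdorff accumulation point of $(\gamma_n)$ is realized by $\rho$.
\end{theorem}

\begin{proof}
Suppose that $\tau_{t_n}$ is bounded for some sequence $t_n\to\infty$. Let $U$ and $s_n$ be given by Proposition \ref{section}, and take $n$ so large that $\Hol(C_t)\in U$ for all $t\ge t_n$. Lifts of paths through a local homeomorphism are unique, so $C_t=s_n(\Hol(C_t))$ for $t\ge t_n$. Thus $C_t$ converges to $s_n(\rho)$, a contradiction. The second assertion is Lemma \ref{unrealized}.
\end{proof}

\section{Degenerate Holonomy}\label{Deg}

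Let $\mc{QF}$ be the space of quasifuchsian representations. For $\rho'\in\mc{QF}$, let $\Omega_+$ be the component of the domain of discontinuity that matches the orientation of $S$, and let $\Omega_-$ be the other one. Put $Q(\rho')=\Omega_+/\rho'(\pi_1(S))$. By Goldman's theorem \cite{Go}, each $C\in\mc P_{\rho'}$ equals $\Gr_N(Q(\rho'))$ for a multiloop $N=N(C)$ that is unique up to isotopy. Each map $\rho'\mapsto\Gr_N(Q(\rho'))$ is a continuous section of $\Hol$. So $N$ is locally constant on $\Hol^{-1}(\mc{QF})$.

From now on, $\rho$ is discrete and faithful and has no parabolics. It has at most two ending laminations, each of which is minimal and fills $S$ \cite{Bo}. We use the following facts.
\begin{itemize}
\item[(K1)] The point $\rho$ has arbitrarily small neighborhoods $U$ for which $U\cap\mc{QF}$ is non-empty and connected (\cite{Bm}, \cite{BB}, \cite{BBCM}). If $C\in\mc P_\rho$ has an injective developing map, then $C$ is a limit of structures $Q(\rho_n)$ with $\rho_n\in\mc{QF}$ (\cite{Bm}).
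\item[(K2)] If $\rho_n\in\mc{QF}$ converge to $\rho$, then they converge strongly \cite{AC}, and their boundary maps $\xi_n\colon\partial\td S\to\RS$ converge uniformly to a continuous map $\xi$ (\cite{Mj1}, \cite{MS}). Every fiber of $\xi$ with more than one point is the set of endpoints of a leaf, or the set of vertices of a complementary ideal polygon, of one ending lamination \cite{Mj2}.
\item[(K3)] A geodesic lamination that contains no ending lamination of $\rho$ is realized by a pleated surface (\cite{Bo}; see also \cite[\S2]{Bk}).
\end{itemize}

Let $C\in\mc P_\rho$, and let $s$ be a local section of $\Hol$ through $C$. By (K1), $N(s(\rho'))$ is the same for all $\rho'\in\mc{QF}$ sufficiently close to $\rho$. We define $N(C)$ to be this multiloop.

\begin{lemma}\label{length}
Let $\rho_n\in\mc{QF}$ converge to $\rho$, let $N$ be a multiloop with a component $\gamma$, and put $C_n=\Gr_N(Q(\rho_n))$. Along a subsequence, $\gamma$ is homotopic to curves of bounded Thurston length on $C_n$.
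\end{lemma}

\begin{proof}
Normalize so that $\rho_n(\gamma)$ and $\rho(\gamma)$ fix $0$ and $\infty$. The fixed points of $\gamma$ cut $\partial\td S$ into open arcs $I$ and $J$. Neither fixed point is an endpoint of a leaf of an ending lamination, so $\xi$ maps $I$ and $J$ into $\C\setminus\{0\}$.

The preimages of $\xi_n(I)$ and $\xi_n(J)$ under $\exp$ are disjoint curves in $\C$. They alternate in the order $\ldots,I_0,J_0,I_1,J_1,\ldots$, where raising the index translates by $2\pi i$. Exchanging $I$ and $J$ if necessary, the strip between $I_0$ and $J_0$ maps onto $\Omega_+$, and the strip between $J_0$ and $I_1$ maps onto $\Omega_-$. All these curves are invariant under translation by one logarithm $\Lambda_n$ of the multiplier of $\rho_n(\gamma)$. By (K2), after choosing the indices and passing to a subsequence, the numbers $\Lambda_n$ and the curves converge.

Let $W_n$ be the strip between $I_0$ and $J_1$. We claim that $W_n$ embeds in $\td C_n$, equivariantly under $\gamma$, with $\exp$ as developing map. The surface $\td C_n$ is obtained by cutting $\Omega_+$ along the lifts of $N$ and inserting a slit sphere along each lift. The sphere inserted along the invariant lift $\td\gamma$ is the part of $W_n$ between two consecutive logarithms of $\td\gamma$. The rest of $W_n$ is a copy of the two sides of $\td\gamma$ in $\Omega_+$. These embed as well: the part of $\Omega_+$ lying beyond any adjacent lift of $N$ embeds in the sphere inserted along that lift.

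It suffices to show that the distance from $I_0$ to $J_1$ is bounded below. For then the limits of these curves are disjoint, and a smooth periodic curve between the limits lies in $W_n$, together with a neighborhood of fixed size, for large $n$. (We adjust its period to $\Lambda_n$ by a nearly isometric linear map.) Each of its points is then the center of a round disk of definite size in $\td C_n$. So one period has bounded Thurston length.

Suppose instead that, along a subsequence, segments of length tending to $0$ join $I_0$ to $J_1$. By periodicity we may assume that they converge to a point. Each of them crosses both the strip over $\Omega_+$ and the strip over $\Omega_-$. So there are crosscuts of $\Omega_+$ and of $\Omega_-$, each joining $\xi_n(I)$ to $\xi_n(J)$, that shrink to a common point $z\ne0,\infty$. Pass to a subsequence along which their endpoints converge in $\partial\td S$.

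Let $\mc L_\pm$ be the set of pairs $(p,p')$ of distinct points of $\partial\td S$ with the following property: there are $p_n\to p$ and $p_n'\to p'$ such that $\xi_n(p_n)$ and $\xi_n(p_n')$ are joined by crosscuts of $\Omega_\pm$ whose spherical diameters tend to $0$. These two sets are closed and $\pi_1(S)$-invariant. They are also disjoint. Indeed, if $(p,p')$ belonged to both, we could join the two crosscuts by the $\xi_n$-images of short arcs near $p$ and $p'$. This would give Jordan curves, of diameter tending to $0$, that separate the two remaining arcs of the limit set. That is impossible, because $\xi$ is non-constant on each arc.

The crosscuts found above give a pair in $\mc L_+$ and a pair in $\mc L_-$, both contained in the fiber $\xi^{-1}(z)$. By (K2), each pair spans a leaf or a diagonal of the same ending lamination $\lambda$. Since $\lambda$ is minimal, the closure of the orbit of either pair contains every leaf of $\lambda$. So $\mc L_+$ and $\mc L_-$ intersect, a contradiction.
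\end{proof}

\begin{theorem}\label{kleinian}
Let $\rho\colon\pi_1(S)\to\PSL$ be discrete and faithful, without parabolics. Then $C\mapsto N(C)$ is an injection from $\mc P_\rho$ to the set of isotopy classes of multiloops. Its image contains every non-empty multiloop. It contains the empty multiloop if and only if some structure in $\mc P_\rho$ has an injective developing map.
\end{theorem}

\begin{proof}
If $N(C)=N(C')$, then the local sections through $C$ and $C'$ agree at all quasifuchsian points near $\rho$. Hence $C=C'$, by continuity.

If $N(C)$ is empty, then $C$ is a limit of structures with injective developing maps, and its own developing map is injective by Hurwitz's theorem. The converse follows from (K1).

Let $N$ be non-empty, with a component $\gamma$. Choose $\rho_n\in\mc{QF}$ converging to $\rho$, and put $C_n=\Gr_N(Q(\rho_n))\cong(\tau_n,L_n)$. By Lemma \ref{length}, we may assume that $\ell_{\tau_n}(\gamma)$ is bounded.

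Suppose that $\tau_n$ leaves every compact set. Choose loops $\gamma_n$ with $\ell_{\tau_n}(\gamma_n)/\ell_{\tau_*}(\gamma_n)\to0$, and pass to a subsequence with Hausdorff limit $\nu$. By Lemma \ref{unrealized} and (K3), $\nu$ contains an ending lamination. This lamination is minimal and filling, so every sufficiently long leaf segment of $\nu$ crosses $\gamma$. Therefore
$$i(\gamma,\gamma_n)\ge c\,\ell_{\tau_*}(\gamma_n)$$
for some $c>0$ and all large $n$. On the other hand, the collar lemma for $\gamma$ on $\tau_n$ bounds $i(\gamma,\gamma_n)$ by a constant times $\ell_{\tau_n}(\gamma_n)$. This contradicts the choice of $\gamma_n$.

So a subsequence of $(\tau_n)$ is bounded. Let $U$ and $s_n$ be given by Proposition \ref{section}. By (K1), we may shrink $U$ so that $U\cap\mc{QF}$ is connected. For a large $n$ we have $\rho_n\in U$, and $s_n(\rho_n)=C_n$ has Goldman multiloop $N$. Hence so does $s_n(\rho')$ for every $\rho'\in U\cap\mc{QF}$. Thus $s_n(\rho)\in\mc P_\rho$ and $N(s_n(\rho))=N$.
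\end{proof}

\end{document}
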